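\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[a4paper,textwidth=15.4cm,textheight=23.2cm,centering]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RR}{\mathcal R}
\newcommand{\VV}{\mathcal V}
\newcommand{\BB}{\mathcal B}
\newcommand{\PP}{\mathcal P}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\eps}{\epsilon}
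\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\title[Half-dimensional collapse]{Half-dimensional collapse of K\"ahler manifolds with Ricci lower bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove a dimension gap for limits of polarized K\"ahler manifolds of complex dimension $n$. If the degree and the diameter are bounded and the Ricci curvature is bounded below, then a collapsed limit has essential real dimension at most $n$, and the Poisson bracket vanishes on it. Under $\Ric(\omega)\geq\omega$ no polarization is needed. The dimension $r$ of a limit then satisfies $2\nu\leq r\leq n+\nu$, where $\nu$ is the dimension of the base of the contraction defined by the limiting K\"ahler class. All these dimensions occur. For metrics in a multiple of the anticanonical class, it follows that the sharp spectral index for noncollapsing is $n+1$ rather than $n^2+1$. The main tool is a Bergman kernel estimate which is uniform under collapse.
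\end{abstract}
\maketitle

\section{Introduction}

\subsection{Polarized limits and a dimension gap}
Let $(M_j,\omega_j)$ be compact connected K\"ahler manifolds of complex dimension $n$ with
\begin{equation}\label{eq:basic}
 \Ric(\omega_j)\geq-\omega_j,\qquad \diam(M_j,\omega_j)\leq D,
\end{equation}
and let $\mu_j$ be the normalized volume measure. A subsequence converges in the measured Gromov--Hausdorff topology to a compact $\mathrm{RCD}(-1,2n)$ space $(Z,d,\mu)$. The rank of the cotangent module of $Z$ is almost everywhere constant \cite{CN,BS}. It is called the essential dimension, and we denote it by $r$.

If the metrics are polarized and the volumes stay away from zero, then $Z$ is homeomorphic to a normal projective variety and $r=2n$. This was proved by Donaldson--Sun under two-sided Ricci bounds \cite{DS} and by Liu--Sz\'ekelyhidi under \eqref{eq:basic} \cite{LS}.

The collapsed case has been studied mainly for Einstein metrics. Kontsevich--Soibelman and Gross--Wilson predicted that maximal degenerations of polarized Calabi--Yau manifolds have limits of real dimension $n$ \cite{KS,GW}. For other degenerations the expected dimension is that of the essential skeleton, which is smaller. Abelian varieties are treated in \cite{Odaka}, and K3 surfaces in \cite{GW,SZ}. In higher dimensions, Y.~Li proved convergence of the potentials \cite{Li25} and, using a theorem of Blum--Liu, the metric SYZ conjecture \cite{Li26}. His arguments rely on a one-parameter algebraic family and on the explicit Calabi--Yau volume form.

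We show that the bound $r\leq n$ is a consequence of the Ricci lower bound and the degree alone. Write $\{f,f'\}=\ip{J\nabla f}{\nabla f'}$ for the Poisson bracket.

\begin{theorem}\label{thm:polarized}
Let $(M_j,\omega_j)$ satisfy \eqref{eq:basic} and converge to $Z$. Suppose that $[\omega_j]=2\pi\eps_jc_1(L_j)$, where $\eps_j>0$ and $L_j$ is an ample line bundle with $L_j^n\leq V$. If $\Vol(M_j)\to0$, then
\[
 r\leq n .
\]
Moreover, any $L^2(\mu_j)$-normalized eigenfunctions $f_j,f_j'$ with bounded eigenvalues satisfy
\begin{equation}\label{eq:poissonintro}
 \int_{M_j}|\{f_j,f_j'\}|\,d\mu_j\longrightarrow0 .
\end{equation}
Every value $0\leq r\leq n$ occurs.
\end{theorem}

Thus a polarized limit of bounded degree either is a projective variety or has lost at least half of its dimension. Equation \eqref{eq:poissonintro} says that $J$ turns every surviving direction into a collapsed one, as it does for a Lagrangian fibration. The manifolds are not assumed to lie in a family, and no upper curvature bound is used. The bounds on the degree and the diameter are both necessary; see Section~\ref{sec:examples}.

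\subsection{Positive Ricci curvature and contractions}
If $\Ric(\omega_j)\geq\omega_j$, then $M_j$ is Fano and the diameter is bounded. H.~Wang recently studied collapsed limits of such metrics \cite{Wang}. He showed that every dimension $0\leq r\leq2n$ occurs and that $r$ bounds the multiplicity of the critical eigenvalue. The last three sections of \cite{Wang} examine what complex geometry can be recovered from such a limit, and observe that the spectral methods there do not produce a holomorphic fibration on $M_j$.

Our second theorem produces one. After passing to a subsequence, the bounded numbers $\int\omega_j^k\wedge c_1(M_j)^{n-k}$ converge. Define the numerical dimension of the limiting class by
\begin{equation}\label{eq:nu}
 \nu=\max\Bigl\{k:\ \lim_j\int_{M_j}\omega_j^k\wedge c_1(M_j)^{n-k}>0\Bigr\}.
\end{equation}

\begin{theorem}\label{thm:fano}
Let $(M_j,\omega_j)$ satisfy $\Ric(\omega_j)\geq\omega_j$ and converge to $Z$. Then
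\[
 2\nu\leq r\leq n+\nu .
\]
For all large $j$, there is a morphism with connected fibers from $M_j$ onto a normal projective variety of dimension $\nu$. Every pair $(\nu,r)$ allowed by these inequalities occurs.
\end{theorem}

The morphism is the Mori contraction of the face of the nef cone approached by $[\omega_j]$. Each complex dimension of its base contributes two real dimensions to the limit, and each complex dimension of its fiber contributes at most one. The class may degenerate at several different rates.

In particular, a limit with $n<r<2n$ forces a nontrivial fibration. For example, metrics with $\Ric(\omega)\geq\omega$ on $\CP^1\times\CP^1$ can collapse to a three-dimensional space, whereas those on $\CP^2$ cannot.

\subsection{Spectral noncollapsing}
Let $\lambda_1\leq\lambda_2\leq\cdots$ be the positive eigenvalues of $-\Delta$, where $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$. Under $\Ric(\omega)\geq\omega$ one has $\lambda_1\geq1$. In his solution of a conjecture of Chu--Wang--Zhang \cite{CWZ}, Wang proved that pinching $\lambda_{n^2+1}$ to one prevents collapse, and that this index is optimal \cite[Theorem~1.2]{Wang}. The next theorem shows that the large index is caused by fibrations.

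\begin{theorem}\label{thm:spectral}
For each $n\geq2$ there are $\delta,v>0$ such that the following hold whenever $\Ric(\omega)\geq\omega$.
\begin{enumerate}[label=(\roman*),leftmargin=2.5em]
\item If $[\omega]$ is a multiple of $c_1(M)$ and $\lambda_{n+1}\leq1+\delta$, then $\Vol(M)\geq v$. The index $n+1$ is optimal.
\item If $\lambda_{n^2}\leq1+\delta$ and $\Vol(M)<v$, then $M$ admits a morphism onto an $(n-1)$-dimensional variety with general fiber $\CP^1$.
\end{enumerate}
\end{theorem}

Part (i) applies to every K\"ahler class when $b_2(M)=1$. We do not determine the isometry type of the limits in (ii). All our results are qualitative, and they concern the essential dimension rather than the Hausdorff dimension.

\subsection{Approximation by rational functions}
We describe the proof in the polarized case. Yau's theorem shows that limits of K\"ahler potentials generate the cotangent module of $Z$. We approximate these potentials by functions $k^{-1}\eps_j\log|G|^2$, where $G$ is a rational function of degree $O(k)$, with an error $O(1/k)$ independent of $j$. Any $n+1$ rational functions satisfy a polynomial relation. In the limit it becomes a linear relation between the differentials of their logarithms, and so $r\leq n$.

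The approximation follows Demailly's method \cite{Dem92}, which Y.~Li used at the same scale for Calabi--Yau degenerations \cite{Li25}. The last step is the classical argument on logarithmic limit sets \cite{Bergman}.

The difficulty is uniformity, since there is no reference family and the partial $C^0$ estimate of \cite{DS,LS} is unavailable. We need $n$ rational functions of bounded degree whose Jacobian is at least $e^{-C/\eps_j}$ on most of $M_j$. If they did not exist, all sections would depend on fewer than $n$ variables, up to very small errors. Counting jets would then give sections of high degree that are extremely small on prescribed balls. We transfer this smallness to a fixed degree by $L^2$ extension, in the spirit of Siu's uniform global generation \cite{Siu}, and obtain too many independent sections.

Section~\ref{sec:potentials} defines differentials of limiting potentials and separates the scales of the K\"ahler class. Section~\ref{sec:jacobian} constructs the nondegenerate rational functions. The approximation theorem and the dimension bounds are proved in Section~\ref{sec:dimension}, and the bracket is treated in Section~\ref{sec:poisson}. Section~\ref{sec:examples} contains the examples and the spectral consequences.

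\section{Potentials and their limiting differentials}\label{sec:potentials}

\subsection{Conventions and normalized estimates}
We treat two settings together.
\begin{enumerate}[leftmargin=3em]
\item[(P)] The hypotheses of Theorem~\ref{thm:polarized} hold. In particular $\eps_j\to0$.
\item[(F)] The hypotheses of Theorem~\ref{thm:fano} hold.
\end{enumerate}
Fix a nonprincipal ultrafilter on the indices. Limits in $j$, boundedness, and the words ``for large $j$'' refer to it. Thus every real sequence has a limit in $[-\infty,\infty]$ and every precompact sequence converges. We often omit the index $j$. Constants are independent of $j$.

Put $dd^c=i\partial\dbar$. A \emph{weight} $\phi$ on a line bundle is the system of local potentials of a Hermitian metric $e^{-\phi}$. It is psh if $dd^c\phi\geq0$. We write line bundles additively, allow real coefficients, and abbreviate $[\omega]=2\pi\eps c_1(L)$ to $[\omega]=\eps L$.

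When $(\Delta u)\mu$ is a measure, $\norm{\Delta u}$ denotes its total variation. The following consequences of \eqref{eq:basic} are standard \cite{PLi}. The Green function bounds give
\begin{equation}\label{eq:green}
 \Bigl\|u-\int u\,d\mu\Bigr\|_1\leq C\norm{\Delta u},\qquad
 \sup u\leq\int u\,d\mu+Ca\quad\text{if }\Delta u\geq-a .
\end{equation}
In the second case $\norm{\Delta u}\leq2a$. For $\rho\leq1$ we have $\mu(B_\rho)\geq c\rho^{2n}$ and the mean value inequality
\begin{equation}\label{eq:mean}
 \sup_{B_{\rho/2}}u\leq C_n\avg_{B_\rho}u\qquad\text{if }u\geq0,\ \Delta u\geq-\rho^{-2}u .
\end{equation}
The maximal function is of weak type $(1,1)$. Summing the Poincar\'e inequality over dyadic balls gives, for Lipschitz $u$,
\begin{equation}\label{eq:telescope}
 \avg_{B_\rho(x)}|u-u(x)|\leq C\rho\,\sup_{t>0}\avg_{B_t(x)}|\nabla u| .
\end{equation}
Finally, we use the truncation estimates of \cite{BG}:
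\begin{equation}\label{eq:truncation}
 \int_{\{|u|<\delta\}}|\partial u|^2d\mu\leq\delta\norm{\Delta u},\qquad
 \mu\{|\partial u|>t\}\leq\frac2t\bigl(\norm u_1\norm{\Delta u}\bigr)^{1/2}.
\end{equation}
The first follows by testing $\Delta u$ against the truncation of $u$ at $\pm\delta$. The second follows from the first and Chebyshev's inequality, after optimizing $\delta$.

\subsection{Admissible sequences}
Realize the convergence $M_j\to Z$ in one compact metric space. Functions $u_j$ converge \emph{in measure} to $u$ if $(\mathrm{id},u_j)_*\mu_j$ converges weakly to $(\mathrm{id},u)_*\mu$. This notion is preserved by continuous functions of finitely many sequences, and is implied by strong $L^2$ convergence. We call $(u_j)$ \emph{admissible} if $\norm{u_j}_1+\norm{\Delta u_j}$ is bounded.

\begin{lemma}\label{lem:differential}
Each admissible sequence determines, linearly, a measurable function $u$ and a measurable one-form $du$ on $Z$ with the following properties.
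\begin{enumerate}[label=(\roman*),leftmargin=2.5em]
\item $u_j\to u$ and $\ip{du_j}{du_j'}\to\ip{du}{du'}$ in measure. Also, $\{u_j,u_j'\}$ converges in measure to a function $\{u,u'\}$ with $|\{u,u'\}|\leq|du||du'|$.
\item $du=0$ almost everywhere on $\{u=0\}$.
\item If $\lim_j\norm{\Delta u_j^{(k)}}\leq C$ for all $k$ and $\lim_k\lim_j\norm{u_j^{(k)}}_1=0$, then $du^{(k)}\to0$ in measure.
\end{enumerate}
For bounded sequences of eigenfunctions with bounded eigenvalues, $du$ is the usual differential.
\end{lemma}
\begin{proof}
Let $P_\tau$ be the heat semigroup. For fixed $\tau>0$, the functions $P_\tau u_j$ are bounded together with their gradients and Laplacians. By Bochner's formula their Hessians are bounded in $L^2$. Hence they converge, uniformly and strongly in $W^{1,2}$, to a Lipschitz function $u^\tau$. The brackets and gradient products of two such sequences are bounded in $W^{1,2}$, so they converge strongly in $L^2$ \cite{AH}.

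We have $\norm{u_j-P_\tau u_j}_1\leq\tau\norm{\Delta u_j}$ and $\norm{\Delta P_\tau u_j}\leq\norm{\Delta u_j}$. By \eqref{eq:truncation}, the difference $u_j-P_\tau u_j$ and its gradient tend to zero in measure as $\tau\to0$, uniformly in $j$. Therefore $u^\tau$, $du^\tau$ and the limiting brackets are Cauchy in measure, and their limits satisfy (i). By (i) and Fatou's lemma, both inequalities in \eqref{eq:truncation} pass to the limit. They give (ii) and (iii).
\end{proof}

\subsection{The scales of the K\"ahler class}
\begin{lemma}\label{lem:scales}
In both settings there are a fixed integer $b$ and nontrivial globally generated line bundles $L_1,\ldots,L_b$ on $M_j$ such that
\[
 [\omega]=\eps_1L_1+\cdots+\eps_bL_b,\qquad C\geq\eps_1\geq\cdots\geq\eps_b>0,
\]
and $L=L_1+\cdots+L_b$ is ample with $L^n\leq C$. In setting \textup{(P)}, $b=1$.
\end{lemma}
\begin{proof}
If $N$ is a nef line bundle and $2N-K_M$ is ample, then a multiple of $N$ depending only on $n$ is globally generated \cite{Kollar}. In (P), the form $\omega/\eps+\Ric(\omega)$ is nonnegative once $\eps\leq1$. Thus the given polarization satisfies this hypothesis, and we replace it by a fixed multiple.

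In (F), the hypothesis holds for every nef $N$. Fano manifolds of dimension $n$ form finitely many deformation families \cite{KMM}. Their nef cones are rational polyhedral and are locally constant in smooth families \cite{Wis}. Hence each nef cone is spanned by a bounded number of globally generated bundles, whose intersection numbers with each other and with $c_1(M)$ are bounded. Write $[\omega]$ as a positive combination of some of them. Then $L$ is ample because $\eps_1L-[\omega]$ is nef. The $\eps_l$ are bounded because $-K_M-[\omega]$ is nef.
\end{proof}

Put $A_i=L_1+\cdots+L_i$, and let $\pi_i:M\to Y_i$ be the Stein factorization of the morphism defined by $A_i$. The bundles $L_1,\ldots,L_i$ are pulled back from $Y_i$. Set
\[
 d_i=\dim Y_i,\qquad d_0=0,\qquad n_i=d_i-d_{i-1},
\]
so that $d_b=n$. Let $i_0$ be the number of indices $l$ with $\lim_j\eps_l>0$. In (F), expanding the integrals in \eqref{eq:nu} shows that $\nu=d_{i_0}$. In (P), we have $i_0=0$ and set $\nu=0$.

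\begin{lemma}\label{lem:count}
For integers $t_1\geq\cdots\geq t_i\geq1$,
\[
 c\prod_{l\leq i}t_l^{n_l}\leq h^0\Bigl(\sum_{l\leq i}t_lL_l\Bigr)\leq C\prod_{l\leq i}t_l^{n_l}.
\]
\end{lemma}
\begin{proof}
For each $l$, choose $n_l$ ratios of sections of $L_l$ with a common denominator, so that all $d_i$ ratios are algebraically independent. Their monomials give the lower bound.

Let $H=\sum t_lL_l$ and $d=d_i$. The image of $M$ under $|H|$ is nondegenerate and has degree at most $H^dL^{n-d}$, so $h^0(H)\leq H^dL^{n-d}+d$. A term $L_{l_1}\cdots L_{l_d}L^{n-d}$ with $l_1\leq\cdots\leq l_d$ is at most $L^n$, and vanishes unless $a\leq d_{l_a}$ for every $a$. Since the $t_l$ decrease, this gives the upper bound.
\end{proof}

\subsection{The filtration by potentials}
Let $\phi,\phi'$ be psh weights on $\sum_{l\leq i}\eps_lL_l$. The difference between $[\omega]$ and this class is nef, so $\norm{\Delta(\phi-\phi')}\leq2n$. By \eqref{eq:green},
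\begin{equation}\label{eq:generator}
 u=\phi-\phi'-\int(\phi-\phi')\,d\mu
\end{equation}
is admissible. Let $\VV_i$ be the measurable subbundle of $T^*Z$ spanned by all the resulting forms $du$, and put $\VV_0=0$. Countably many of these forms suffice to span $\VV_i$.

We also have $du\in\VV_i$ when $\phi,\phi'$ are psh weights on $\sum_{l\leq i}t_lL_l$ with $0\leq t_l\leq C\eps_l$. To see this, divide by $C$ and add a common smooth semipositive weight. In particular $\VV_{i-1}\subset\VV_i$.

\begin{lemma}\label{lem:generate}
We have $\rank\VV_{i_0}\leq2\nu$ and $\VV_b=T^*Z$. More precisely, if $f_j$ are normalized nonconstant eigenfunctions with bounded eigenvalues, then $df$ is a limit in measure of multiples of the generators of $\VV_b$.
\end{lemma}
\begin{proof}
A psh function on a compact connected fiber is constant. Hence the functions \eqref{eq:generator} factor through $\pi_i$, and the Gram determinant of any $2d_i+1$ of their differentials vanishes. Lemma~\ref{lem:differential}(i) gives the first assertion.

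The functions $\Delta f_j$ are uniformly bounded. For small $t>0$, Yau's theorem \cite{Yau} gives K\"ahler potentials with
\[
 (\omega+dd^c\varphi_t)^n=(1+t\Delta f)\,\omega^n,\qquad\int\varphi_t\,d\mu=0 .
\]
The arithmetic--geometric mean inequality yields
\[
 n+\Delta\varphi_t\geq n(1+t\Delta f)^{1/n}\geq n+t\Delta f-Ct^2 .
\]
Thus $\Delta(\varphi_t/t-f)\geq-Ct$, and \eqref{eq:green} gives $\norm{\varphi_t/t-f}_1\leq Ct$. The function $\varphi_t$ has the form \eqref{eq:generator} with $i=b$. By Lemma~\ref{lem:differential}(iii), $t^{-1}d\varphi_t\to df$ in measure. Differentials of eigenfunctions span $T^*Z$, and eigenfunctions of $Z$ are limits of those of $M_j$ \cite{AH}. This proves $\VV_b=T^*Z$.
\end{proof}

\section{Nondegenerate systems of rational functions}\label{sec:jacobian}

\subsection{Moderate and negligible quantities}
Fix $1\leq i\leq b$. Write $A,\pi,d,\eps$ for $A_i,\pi_i,d_i,\eps_i$, and put $T=1/\eps$. Then $T\geq c>0$, but $T$ need not tend to infinity. A sequence of nonnegative numbers is \emph{moderate} if it is at most $e^{CT}$ for some $C$. It is \emph{negligible} if it is at most $e^{-CT}$ for every $C$. A sequence which is not negligible has a moderate reciprocal.

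The class $[\omega]-\eps A$ contains a smooth semipositive form. Hence $A$ has a smooth weight $\phi_0$ with
\[
 dd^c\phi_0\leq T\omega,
\]
with equality in (P). Pointwise norms are taken with respect to $\omega$ and $\phi_0$. For a nonzero holomorphic form $\sigma$ of any degree with values in $kA$, Bochner's formula gives
\begin{equation}\label{eq:bochner}
 \Delta|\sigma|^2\geq|\nabla\sigma|^2-C_kT|\sigma|^2,\qquad \Delta\log|\sigma|^2\geq-C_kT .
\end{equation}
Only the Ricci lower bound and the trace of $dd^c\phi_0$ enter here. Consequently $\norm{\nabla\sigma}_2^2\leq C_kT\norm\sigma_2^2$, and
\begin{equation}\label{eq:suplog}
 \sup\log|\sigma|^2\leq\int\log|\sigma|^2d\mu+C_kT .
\end{equation}
In particular, the supremum and $L^2$ norms agree up to moderate factors. If $\sup|\sigma|$ is moderate and not negligible, then $\eps\log|\sigma|^2$ is admissible. In that case $|\sigma|^{-1}$ is moderate outside a set of any prescribed small measure.

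Fix $s_0\in H^0(A)$ with $\sup|s_0|=1$, and put $w=|s_0|^2$. Define
\[
 \RR_k=\{s/s_0^k:\ s\in H^0(kA)\},\qquad\norm G_k=\sup w^{k/2}|G| .
\]
Then $\RR_k\subset\RR_{k+1}$, and Lemma~\ref{lem:count} gives $ck^d\leq\dim\RR_k\leq Ck^d$. For $G=s/s_0^k$, the form $s_0^{k+1}dG=s_0\nabla s-ks\nabla s_0$ is holomorphic. Its supremum is therefore at most $e^{C_kT}\norm G_k$.

Let $F=(F_1,\ldots,F_p)$ be a sequence of $p$-tuples in $\RR_k$, with $k$ fixed and $\norm{F_a}_k\leq1$. Write $dF=dF_1\wedge\cdots\wedge dF_p$. We call $F$ \emph{nondegenerate} if
\[
 \int\log|dF|\,d\mu\geq-CT .
\]
By \eqref{eq:suplog}, this holds exactly when the supremum of $s_0^{p(k+1)}dF$ is not negligible.

\begin{theorem}\label{thm:jacobian}
There is a nondegenerate system with $p=d$.
\end{theorem}

Elements of $\RR_k$ factor through $\pi$, so always $p\leq d$. For the rest of this section, let $F$ be a nondegenerate system in some $\RR_{k_0}$, with $p$ as large as possible among all degrees. We allow $p=0$, with $dF=1$. Put
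\[
 k_1=k_0+1,\qquad \sigma=s_0^{pk_1}dF,\qquad m=k_0(p+1)+1 .
\]
By maximality, for each fixed $k$ the sequence
\begin{equation}\label{eq:eta}
 \eta_k=\sup_{\norm G_k\leq1}\ \sup_M\,\bigl|\sigma\wedge s_0^{k+1}dG\bigr|
\end{equation}
is negligible. Otherwise a maximizer $G$ could be added to $F$.

\subsection{Estimates on the fibers}
Let $X\subset M$ be any affine Zariski open set on which $s_0$ and $dF$ do not vanish and $K_M$ is trivial. Put $X_c=X\cap F^{-1}(c)$, and disintegrate $\mu=\int\mu_c\,dc$ with respect to Lebesgue measure on $\C^p$. The closure of $X_c$ consists of components of the expected dimension in an intersection of $p$ members of the free system $|k_0A|$. Its volume is thus at most $CA^p\cdot[\omega]^{n-p}\leq CT^p\Vol(M)$. The coarea formula gives
\begin{equation}\label{eq:coarea}
 \int_{X_c}|dF|^2d\mu_c=c_{n,p}\frac{\Vol(X_c)}{\Vol(M)}\leq CT^p .
\end{equation}

Set $\mu'=\mu$ in (F) and $\mu'=w^{2\eps}\mu$ in (P). For large $j$ we have $w\mu\leq\mu'\leq\mu$.

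\begin{lemma}\label{lem:L2}
Let $\psi$ be psh on $X$, and let $\norm\cdot$ be the norm of $L^2(X_c,e^{-\psi}\mu_c')$.
\begin{enumerate}[label=(\roman*),leftmargin=2.5em]
\item If $u$ is smooth on $X_c$ with $\norm u<\infty$, and $f$ is its orthogonal projection onto the holomorphic functions, then $\norm{u-f}\leq\norm{\dbar u}$.
\item Every holomorphic $f$ on $X_c$ with $\norm f<\infty$ extends to a holomorphic function $H$ on $X$ with
\[
 \int_X|H|^2w^me^{-\psi}d\mu\leq C_n(1+|c|^2)^{p+1}\norm f^2 .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\mu'=e^{-\chi}|\Omega|^2$, where $\Omega$ is a nowhere vanishing holomorphic $n$-form on $X$. Then $dd^c\chi$ equals $\Ric(\omega)$ in (F) and $\Ric(\omega)+2\omega$ in (P). In both cases $dd^c\chi\geq\omega$. Since $\mu_c'$ is a constant multiple of $e^{-\chi}|\Omega/dF|^2$, part (i) is the H\"ormander--Demailly estimate for top-degree forms on the Stein manifold $X_c$ \cite{Dem82}.

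Ohsawa's extension theorem on the Stein manifold $X$ \cite{Ohsawa}, with the psh weight $\chi+\psi$, gives an extension satisfying
\[
 \int_X|H|^2(1+|F-c|^2)^{-p-1}e^{-\psi}d\mu'\leq C_n\norm f^2 .
\]
Part (ii) follows from $1+|F-c|^2\leq C_n(1+|c|^2)w^{-k_0}$ and $\mu'\geq w\mu$.
\end{proof}

\subsection{Lowering the degree}
The next lemma replaces a function of arbitrary degree $k$ by one of fixed degree which behaves like its $k$th root.

\begin{lemma}\label{lem:lower}
Suppose $p<d$. Let $k$ be fixed and let $G\in\RR_k$ satisfy $\norm G_k=1$. There is $H\in\RR_{m+1}$ with $\norm H_{m+1}=1$ such that
\[
 \int|H|^2w^m|G|^{-2/k}d\mu\quad\text{is moderate.}
\]
\end{lemma}
\begin{proof}
Write $G=s/s_0^k$. The sequence $y=\eps\log(|\sigma|^2|s_0|^2|s|^2)$ is admissible. Let $\zeta$ be a smooth function of $y/R$ which equals one for $y\geq-R$ and zero for $y\leq-2R$. By \eqref{eq:truncation}, $\int|\nabla\zeta|^2d\mu\leq C/R$. Also $\int\zeta^2d\mu'\geq c>0$ for all large $R$, because $y$ and $\eps\log w$ are bounded in $L^1$. Fix $R$ so that
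\begin{equation}\label{eq:zeta}
 \int|\nabla\zeta|^2d\mu'\leq10^{-3}\int\zeta^2d\mu' .
\end{equation}
On $\supp\zeta$, the quantities $w$, $|dF|$, $|G|$ and their reciprocals are moderate.

Choose a smooth $g\geq0$ supported in $(-1,1)$ with $\sum_{l\in\Z}g(t-l)^2=1$, and set
\[
 u_l=\zeta\,g(\log|G|^2-l).
\]
The derivative of $\log G$ along the fibers of $F$ has norm $|dF\wedge dG|/(|dF||G|)$. By \eqref{eq:eta}, it tends to zero uniformly on $\supp\zeta$. Summing over $l$ and integrating over $c$, we deduce from \eqref{eq:zeta} that some pair $(c,l)$ satisfies
\[
 \int_{X_c}|\dbar u_l|^2d\mu_c'\leq\frac1{100}\int_{X_c}u_l^2\,d\mu_c',\qquad\int_{X_c}u_l^2\,d\mu_c'>0,
\]
where $\dbar$ is taken along $X_c$.

Apply Lemma~\ref{lem:L2} with $\psi=k^{-1}\log|G|^2$. On $S=X_c\cap\supp u_l$ this weight oscillates by at most two, so $\norm{\dbar u_l}\leq\frac12\norm{u_l}$. The holomorphic projection $f$ of $u_l$ therefore satisfies $\norm{u_l}\leq2\norm f$, and
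\[
 \norm f^2=\ip f{u_l}\leq\sup_S|f|\,\norm{\mathbf 1_S}\,\norm{u_l}\leq2\sup_S|f|\,\norm{\mathbf 1_S}\,\norm f .
\]
By \eqref{eq:coarea}, $\norm{\mathbf 1_S}$ is moderate. After scaling $f$, we may thus assume that $\norm f$ is moderate and that $f(x)=1$ at some $x\in S$.

The number $|c|=|F(x)|$ is moderate. Hence the extension $H$ in Lemma~\ref{lem:L2}(ii) makes $\int|H|^2w^m|G|^{-2/k}d\mu$ moderate. Since $|G|^{-2/k}\geq w$, the section $Hs_0^{m+1}$ has moderate $L^2$ norm and extends holomorphically to $M$. So $H\in\RR_{m+1}$. Its norm is not negligible, because $H(x)=1$ and $w(x)^{-1}$ is moderate. Dividing $H$ by its norm proves the lemma.
\end{proof}

\subsection{Jets at very small scales}
Put $s_a=F_as_0^{k_0}$ and $\tau_a=s_0^{k_1}dF_a$. The function
\[
 Q=|\nabla s_0|^2+\sum_{a=1}^p\bigl(|\nabla s_a|^2+|\nabla\tau_a|^2\bigr)
\]
has moderate integral. A sequence of points $x\in M_j$ is \emph{good} if
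\[
 \sup_{t>0}\avg_{B_t(x)}Q,\qquad w(x)^{-1},\qquad|\sigma(x)|^{-1}
\]
are moderate. By the maximal inequality and \eqref{eq:suplog}, good sequences exist. Given $H\in\RR_{m+1}$ of norm one, we can also require that $|H(x)|^{-1}$ be moderate.

Near a good point, \eqref{eq:eta} makes each element of $\RR_k$ behave like a holomorphic function of $p$ variables. The following lemma expresses this by a count of Taylor coefficients.

\begin{lemma}\label{lem:jets}
Let $x$ be good, let $k$ be fixed, and put $\ell=(2n+1)k$. There are a negligible sequence $\varrho>0$, a fixed integer $N$, and subspaces $W_x\subset\RR_k$ of codimension at most $\binom{\ell+p}p$ such that
\[
 w^N|G|^{2/k}\leq C\varrho^{2n+1}\quad\text{on }B_\varrho(x)
\]
for all $G\in W_x$ with $\norm G_k\leq1$.
\end{lemma}
\begin{proof}
Let $\PP$ be the space of polynomials in $F$ of degree at most $\ell$. Put $k'=2k_1\ell$, so that $\PP+\RR_k\subset\RR_{k'}$. Choose a positive negligible $\eta\geq\eta_k$, and put $t=\exp(-\sqrt{T\log(1/\eta)})$. Both $t$ and $\eta t^{-\ell}$ are negligible. Define
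\[
 O_G(\rho)=\min_{P\in\PP}\ \sup_{B_\rho(x)}w^{k'/2}|G-P| .
\]
We claim that there is $\theta=\theta(n,\ell)\in(0,1)$ such that, for large $j$,
\begin{equation}\label{eq:decay}
 O_G(\theta\rho)\leq\max\{\theta^\ell O_G(\rho),\,t^\ell\}\qquad\text{whenever }\norm G_k\leq1,\ \rho\leq\sqrt t .
\end{equation}

Assume this claim. Since $O_G(\sqrt t)\leq1$, iteration gives $O_G(t)\leq Ct^{\ell/2}$. Let $W_x$ consist of those $G\in\RR_k$ which are orthogonal to $\PP$ in $L^2(B_t(x),w^{k'}\mu)$. For such $G$,
\[
 \avg_{B_t(x)}w^{k'}|G|^2\leq O_G(t)^2\leq Ct^\ell .
\]
By \eqref{eq:mean}, the same bound holds pointwise on $B_{t/2}(x)$. Taking $k$th roots proves the lemma with $\varrho=t/2$ and $N=k'/k$.

Suppose now that \eqref{eq:decay} fails for sequences $G$ and $\rho$, with $\theta$ to be chosen below. Rescale the metric by $\rho^{-2}$ and normalize the measure of $B_1(x)$. The spaces converge to a pointed $\mathrm{RCD}(0,2n)$ space $Z'$. From now on, balls and gradients refer to the rescaled metric. Put $\tilde s_0=s_0/|s_0(x)|$ and $\tilde w=|\tilde s_0|^2$.

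The Gram matrix of the $dF_a$ at $x$ is moderate and has a moderate inverse. Hence there is a matrix $\Lambda$, moderate with moderate inverse, such that $f=\rho^{-1}\Lambda(F-F(x))$ has orthonormal differentials at $x$. Apply \eqref{eq:telescope} to $w$, to $\ip{\tau_a}{\tau_{a'}}$ and to $|s_a-F_a(x)s_0^{k_0}|$. On each fixed ball, we find that
\begin{equation}\label{eq:blowup}
 \norm{\nabla\tilde s_0}_2,\qquad\norm{\tilde w-1}_1,\qquad\bigl\|\tilde w^{k_1}\ip{df_a}{df_{a'}}-\delta_{aa'}\bigr\|_1
\end{equation}
are negligible, and that $\norm{\tilde w^{k_0/2}f}_1$ is moderate. By \eqref{eq:mean}, $\tilde w$ and $\tilde w^{k_1/2}|df_a|$ are locally bounded, and $\tilde w^{k_0/2}|f|$ is locally moderate.

Subtract a moderate constant from $f$ so that the smooth map $\hat f=\tilde w^{k_1}f$ has mean zero on $B_1$. Since $|d\tilde w|\leq C\tilde w^{1/2}|\nabla\tilde s_0|$, the preceding bounds give
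\[
 d\hat f-\tilde w^{k_1}df\longrightarrow0\quad\text{in }L^2_{\mathrm{loc}} .
\]
Thus $\hat f$ is locally bounded in $W^{1,2}$, and $\dbar\hat f\to0$. Moreover, $|\hat f_a|$ is the norm of the holomorphic section $f_a\tilde s_0^{2k_1}$, so it is locally bounded by \eqref{eq:mean}.

Because $\Delta=-\dbar^*\dbar$, the gradient of $\hat f$ differs from that of its harmonic replacement on a ball by $o(1)$ in $L^2$. By the stability of harmonic functions \cite{AH2}, $\hat f$ converges strongly in $W^{1,2}_{\mathrm{loc}}$ to a harmonic map $f_\infty:Z'\to\C^p$. By \eqref{eq:blowup}, the real and imaginary parts of its components have orthogonal gradients of the same constant length. The splitting theorem \cite{Gigli,ABS} gives $Z'=\C^p\times Z''$, with $f_\infty$ a fixed multiple of the projection, up to translation.

Subtract from $G$ the minimizing element of $\PP$ and normalize. We obtain $G\in\RR_{k'}$ with
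\begin{equation}\label{eq:failure}
 \sup_{B_1}\tilde w^{k'/2}|G|=1,\qquad\min_{P\in\PP}\sup_{B_\theta}\tilde w^{k'/2}|G-P|>\theta^\ell .
\end{equation}
Subtracting an element of $\PP$ does not change $dF\wedge dG$, and $O_G(\rho)>t^\ell$ held before normalization. Hence
\begin{equation}\label{eq:wedge}
 |df_1\wedge\cdots\wedge df_p\wedge dG|\leq e^{CT}\eta t^{-\ell}\longrightarrow0\quad\text{on }\{\tilde w\geq\tfrac12\}.
\end{equation}

Let $s=G\tilde s_0^{k'}$ and $\hat G=\tilde w^{k'}G=\ip s{\tilde s_0^{k'}}$. By \eqref{eq:bochner}, $\nabla s$ is bounded in $L^2(B_{3/4})$. So $\hat G$ is bounded in $W^{1,2}(B_{3/4})$, and $d\hat G-\tilde w^{k'}dG\to0$ in $L^2$. As before, $\hat G$ converges strongly in $W^{1,2}(B_{1/2})$ to a function $G_\infty$ with $|G_\infty|\leq1$. By \eqref{eq:wedge}, $dG_\infty$ is a complex linear combination of the $df_{\infty,a}$ almost everywhere. On the product of the balls of radius $1/4$, the function $G_\infty$ is therefore independent of $Z''$ and holomorphic on $\C^p$.

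Its Taylor polynomial $P$ of degree $\ell$ satisfies $|G_\infty-P(f_\infty)|\leq C(n,\ell)\theta^{\ell+1}$ on $B_{3\theta}$, for small $\theta$. The functions $\tilde w^{k'/2}|G-P(f)|$ are uniformly bounded on $B_{2\theta}$, because $k'=2k_1\ell$. They converge in measure to $|G_\infty-P(f_\infty)|$, and they are norms of holomorphic sections. By \eqref{eq:mean},
\[
 \sup_{B_\theta}\tilde w^{k'/2}|G-P(f)|\leq C'(n,\ell)\theta^{\ell+1}+o(1).
\]
This contradicts \eqref{eq:failure} if $C'\theta\leq\frac12$.
\end{proof}

\subsection{Construction of too many sections}
\begin{proof}[Proof of Theorem~\ref{thm:jacobian}]
Suppose $p<d$. Fix an integer $q$ with $q>\dim\RR_{m+1}$ for large $j$. Since $\dim\RR_k\geq ck^d$, we can then fix $k$ such that
\[
 \dim\RR_k>q\binom{(2n+1)k+p}p .
\]
For $a=1,\ldots,q$, choose successively:
\begin{itemize}[leftmargin=2em]
\item $G_a\in\RR_k$ of norm one, lying in $W_{x_l}$ for every $l<a$;
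\item $H_a\in\RR_{m+1}$, associated with $G_a$ by Lemma~\ref{lem:lower};
\item a good sequence $x_a$ for which $|H_a(x_a)|^{-1}$ is moderate.
\end{itemize}
For $l<a$, Lemmas~\ref{lem:lower} and~\ref{lem:jets} give
\[
 \int_{B_\varrho(x_l)}|H_a|^2w^{m+N}d\mu\leq e^{CT}\varrho^{2n+1},
\]
with $\varrho$ negligible. The ball has measure at least $c\varrho^{2n}$, so \eqref{eq:mean} shows that $|H_a(x_l)|$ is negligible.

All entries of the matrix $(H_a(x_l))$ are moderate. The product of its diagonal entries is not negligible, while every other term of its determinant is negligible. Thus $H_1,\ldots,H_q$ are linearly independent in $\RR_{m+1}$, contrary to the choice of $q$.
\end{proof}

\section{Uniform approximation and the dimension bounds}\label{sec:dimension}

\subsection{The Bergman kernel estimate}
We keep the notation of Section~\ref{sec:jacobian}, now with $p=d$. Let $E$ be a line bundle pulled back from $Y_i$, and let $\Phi$ be a psh weight on $E$. Choose an orthonormal basis $(S_a)$ of the sections of $E+mA$ for which $\int|S|^2e^{-\Phi-m\phi_0}d\mu$ is finite. Set
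\[
 \BB_\Phi=\sum_a|S_a|^2e^{-\Phi-m\phi_0}.
\]
In this subsection, $|S|$ is the modulus in a local trivialization.

\begin{theorem}\label{thm:bergman}
There is a constant $C$, independent of $E$ and $\Phi$, such that
\begin{equation}\label{eq:bergman}
 \int\log^-\BB_\Phi\,d\mu\leq CT .
\end{equation}
Consequently, some $S\in H^0(E+mA)$ satisfies
\begin{equation}\label{eq:section}
 \int\bigl|\log|S|^2-\Phi-m\phi_0\bigr|\,d\mu\leq CT+\log\bigl(1+h^0(E+mA)\bigr).
\end{equation}
If $d=n$, then also
\begin{equation}\label{eq:pointwise}
 \BB_\Phi\geq e^{-CT}w^{2m}|\sigma|^2\quad\text{almost everywhere.}
\end{equation}
\end{theorem}
\begin{proof}
Shrink $X$ so that $E$ is trivial on it and $\pi$ is a submersion there. Let $x\in X$ satisfy $\Phi(x)>-\infty$, put $c=F(x)$, and let $X_c^x$ be the component of $X_c$ through $x$. Since $p=d$, this component lies in a fiber of $\pi$. On that compact fiber, $E$ is trivial and $\Phi$ is constant. So there is a holomorphic $f$ on $X_c$ with $|f|^2e^{-\Phi}=1$ on $X_c^x$ and $f=0$ on the other components.

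Let $H$ be its extension from Lemma~\ref{lem:L2}(ii). Then $Hs_0^m$ extends to a section of $E+mA$ on $M$, with squared norm at most $Cw(x)^{-m}\mu_c(X_c^x)$. The extremal property of the Bergman kernel gives
\begin{equation}\label{eq:extremal}
 \BB_\Phi(x)\geq C^{-1}w(x)^{2m}\big/\mu_c(X_c^x).
\end{equation}
If $d=n$, then $X_c^x=\{x\}$ has mass $c_{n,n}\Vol(M)^{-1}|dF(x)|^{-2}$. Since $\Vol(M)\geq c\eps^n$ and $|dF|\geq|\sigma|$, this proves \eqref{eq:pointwise}.

In general, let $\kappa(c)=\mu_c(X_c)$ be the density of $F_*\mu$. Jensen's inequality on $X_c$ and \eqref{eq:coarea} give
\[
 \kappa(c)\log^+\kappa(c)\leq\kappa(c)\log^+(CT^d)+\int_{X_c}\log^-|dF|^2\,d\mu_c .
\]
Integrate over $c$ and use nondegeneracy. We obtain $\int\log^+\kappa(F)\,d\mu\leq CT$. Together with \eqref{eq:extremal} and $\norm{\log w}_1\leq CT$, this proves \eqref{eq:bergman}.

Jensen's inequality also gives $\int\log^+\BB_\Phi\,d\mu\leq\log(1+h^0(E+mA))$. Let $S=\sum\xi_aS_a$, with independent standard complex Gaussian coefficients. At almost every point, $\log|S|^2-\Phi-m\phi_0-\log\BB_\Phi$ has the distribution of $\log|\xi_1|^2$. Averaging over $\xi$ proves \eqref{eq:section}.
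\end{proof}

For $k\geq1$, put
\[
 t_l=\lceil k\eps_l/\eps\rceil+m,\qquad E_k=\sum_{l\leq i}t_lL_l .
\]
Then $t_i=k+m$ and $t_l\leq(k+m+1)\eps_l/\eps$.

\begin{corollary}\label{cor:approx}
Suppose $i>i_0$, and let $u$ be as in \eqref{eq:generator}. For each $k$ there is a ratio $G$ of two sections of $E_k$ such that
\[
 u^{(k)}=k^{-1}\eps\log|G|^2
\]
is admissible, and $du^{(k)}\to du$ in measure as $k\to\infty$.
\end{corollary}
\begin{proof}
Complete $k\phi/\eps$ and $k\phi'/\eps$ to psh weights on $E_k-mA$ by adding the same smooth semipositive weight. Apply \eqref{eq:section} to both, and let $G$ be the ratio of the two sections. Since $\eps\to0$ and $h^0(E_k)\leq C(t_1)^n$, we have $\eps\log h^0(E_k)\to0$ for fixed $k$. After multiplying $G$ by a constant, we get $\norm{u^{(k)}-u}_1\leq C/k$ for large $j$.

The coefficients of $k^{-1}\eps E_k$ are at most $(m+2)\eps_l$. Hence $\norm{\Delta u^{(k)}}$ is bounded independently of $k$, and Lemma~\ref{lem:differential}(iii) applies.
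\end{proof}

\subsection{Algebraic dependence and rank}
\begin{proposition}\label{prop:rank}
If $i>i_0$, then $\rank\VV_i\leq\rank\VV_{i-1}+n_i$ almost everywhere.
\end{proposition}
\begin{proof}
Let $u_0,\ldots,u_{n_i}$ be as in \eqref{eq:generator}. We must show that their differentials are almost everywhere dependent modulo $\VV_{i-1}$. This condition is preserved by convergence in measure. By Corollary~\ref{cor:approx}, we may therefore fix $k$ and assume that $u_a=k^{-1}\eps\log|G_a|^2$, where $G_a=S_a/S_a'$ and $S_a,S_a'\in H^0(E_k)$.

For an integer $N$, let $\gamma$ range over $\{0,\ldots,N\}^{n_i+1}$ and let $\alpha_\gamma\in H^0(N\sum_{l<i}t_lL_l)$. The expression
\[
 \sum_\gamma\alpha_\gamma\prod_aS_a^{\gamma_a}(S_a')^{N-\gamma_a}
\]
is linear in $(\alpha_\gamma)$, and lies in a space of dimension at most $h^0((n_i+2)NE_k)$. By Lemma~\ref{lem:count}, the source and the target have dimensions
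\[
 \geq cN^{d_i+1}\prod_{l<i}t_l^{n_l}\qquad\text{and}\qquad\leq CN^{d_i}(k+m)^{n_i}\prod_{l<i}t_l^{n_l},
\]
respectively. For a large $N$ independent of $j$, there is thus a nontrivial relation $\sum\alpha_\gamma G^\gamma=0$.

At almost every point of $M_j$, the two largest terms of this relation have moduli in a bounded ratio. For distinct $\gamma,\gamma'$ with nonzero coefficients, put
\[
 z_{\gamma\gamma'}=\eps\log|\alpha_\gamma/\alpha_{\gamma'}|^2+k\sum_a(\gamma_a-\gamma_a')u_a .
\]
Then $\min|z_{\gamma\gamma'}|\leq C\eps\to0$, the minimum being over all pairs.

The first summand of $z_{\gamma\gamma'}$ is a difference of psh weights on $\eps N\sum_{l<i}t_lL_l$, whose coefficients are at most $C\eps_l$. If its mean is unbounded, then $|z_{\gamma\gamma'}|\to\infty$ in measure by \eqref{eq:green}, and we discard the pair. Otherwise this summand is admissible and its differential lies in $\VV_{i-1}$.

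The zero sets of the remaining limits $z_{\gamma\gamma'}$ cover $Z$ up to a null set. On each of them, Lemma~\ref{lem:differential}(ii) gives $\sum_a(\gamma_a-\gamma_a')\,du_a\in\VV_{i-1}$ almost everywhere.
\end{proof}

\begin{proof}[Proof of the dimension bounds in Theorems~\ref{thm:polarized} and~\ref{thm:fano}]
Lemma~\ref{lem:generate} and Proposition~\ref{prop:rank} give
\[
 r=\rank\VV_b\leq2\nu+\sum_{i>i_0}n_i=n+\nu .
\]
In (P), this is $r\leq n$.

For the lower bound in (F), assume $\nu\geq1$ and apply Theorem~\ref{thm:jacobian} with $i=i_0$. Now $T$ is bounded. For $c\in\{0,1,\sqrt{-1}\}$, the norms $\norm{F_a-c}_{k_0}$ are bounded, and nondegeneracy keeps them away from zero. Hence the sequences $u_{a,c}=\log|F_a-c|^2$ are admissible. On sets of measure at least $\frac12$, the quantities $|u_{a,c}|$, $|dF_a|$ and $|dF|^{-1}$ are bounded.

The three values of $c$ are not collinear. On these sets, the real and imaginary parts of $dF_a$ are therefore combinations of the $du_{a,c}$ with bounded coefficients. So the sum of the principal minors of order $2\nu$ in the Gram matrix of the $du_{a,c}$ is bounded away from zero there. By Lemma~\ref{lem:differential}(i), $T^*Z$ has rank at least $2\nu$ on a set of positive measure. Thus $r\geq2\nu$.

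The morphism in Theorem~\ref{thm:fano} is $\pi_{i_0}$, or the constant map if $i_0=0$. It exists for all large $j$ in the usual sense, since the ultrafilter was arbitrary.
\end{proof}

\section{Vanishing of the Poisson bracket}\label{sec:poisson}

We now work in setting (P), so that $A=L$, $d=n$ and $\eps\to0$. The idea is to replace $\omega^{n-1}$ by an average of algebraic curves of bounded degree. On a curve, the bracket of two logarithms is controlled by the identity which bounds the area of an amoeba \cite{Mikhalkin,PR}.

\begin{proposition}\label{prop:bracket}
Fix $k$, and let $S_1,\ldots,S_4\in H^0(kL)$ have supremum norm one. Put $G=S_1/S_2$, $G'=S_3/S_4$, $v=\eps\log|G|^2$ and $v'=\eps\log|G'|^2$. Then $\{v,v'\}=0$ almost everywhere on $Z$.
\end{proposition}
\begin{proof}
For $N\geq m$, let $\BB_N$ be the Bergman function of $NL$ with weight $N\phi_0$, and put $\psi_N=N^{-1}\eps\log\BB_N$. Then
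\[
 \omega+dd^c\psi_N=N^{-1}\eps\,\iota_N^*\omega_{\mathrm{FS}},
\]
where $\iota_N$ is the morphism given by an orthonormal basis. By \eqref{eq:mean}, $\BB_N\leq C(NT)^n$. With \eqref{eq:pointwise}, this gives
\begin{equation}\label{eq:psi}
 y_0/N\leq\psi_N\leq o(1),\qquad y_0=\eps\log(w^{2m}|\sigma|^2)-C .
\end{equation}
Take $C$ so large that $y_0\leq0$, and put $y_a=\eps\log|S_a|^2$ for $1\leq a\leq4$. All five sequences $y_a$ are admissible and nonpositive, and $dd^cy_a\geq-C\omega$. For $y_0$, this uses the Ricci lower bound and the fact that $\sigma$ is a form of top degree.

\smallskip
\noindent\emph{Step 1: algebraic curves.} Let $\Gamma$ be the intersection of $n-1$ general members of $|NL|$. On $\Gamma$ we have $d\log G\wedge d\log G'=0$, and hence
\[
 dv\wedge dv'=4\eps^2\,d\arg G\wedge d\arg G' .
\]
A regular preimage of $(\alpha,\alpha')$ under $(\arg G,\arg G')$ gives an isolated solution on $\Gamma\times\overline\Gamma$ of
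\[
 G(x)=e^{2i\alpha}\overline{G(x')},\qquad G'(x)=e^{2i\alpha'}\overline{G'(x')}.
\]
By B\'ezout's theorem there are at most $2\deg(G|_\Gamma)\deg(G'|_\Gamma)\leq C_N$ such solutions. Thus $\int_\Gamma|dv\wedge dv'|\leq C_N\eps^2$. Averaging over $\Gamma$ by Crofton's formula, we obtain
\begin{equation}\label{eq:crofton}
 \int_M\bigl|dv\wedge dv'\wedge(\omega+dd^c\psi_N)^{n-1}\bigr|\leq C_N\eps^{n+1}\leq C_N\eps\Vol(M).
\end{equation}

\smallskip
\noindent\emph{Step 2: change of the K\"ahler form.} Let $\vartheta$ be a smooth function supported in $(-1,1)$, with $0\leq\vartheta\leq1$ and $\vartheta=1$ near zero. Fix $\tau,\delta,R>0$, and set
\[
 \xi=v-P_\tau v,\qquad\xi'=v'-P_\tau v',\qquad
 \zeta=\vartheta(\xi/\delta)\,\vartheta(\xi'/\delta)\,\vartheta\Bigl(R^{-1}\sum_ay_a\Bigr).
\]
Let $g_j$ be smooth, uniformly bounded and uniformly Lipschitz. We show that
\begin{equation}\label{eq:weak}
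 \int g\zeta\{v,v'\}\,d\mu_j\longrightarrow0 .
\end{equation}

On $\supp\zeta$, each $y_a$ lies in $[-R,0]$. Choose a smooth increasing convex function $\lambda$ which is constant below $-R-1$ and has $\lambda''\geq1$ on $[-R,0]$. For a large constant $C$,
\[
 \widehat\omega=C\omega+dd^c\sum_a\lambda(y_a)\ \geq\ \omega+\sum_a\lambda''(y_a)\,i\partial y_a\wedge\dbar y_a
\]
is a smooth K\"ahler form in the class $C[\omega]$. On $\supp\zeta$, the forms $dv$, $dv'$ and $d(g\zeta)$ are bounded with respect to $\widehat\omega$.

Given $\kappa>0$, take $N>R/\kappa$ and let $\psi$ be a regularized maximum of $\psi_N$ and $-2\kappa$. By \eqref{eq:psi}, we have $\psi=\psi_N$ near $\supp\zeta$ and $|\psi|\leq3\kappa$ for large $j$. Put $\omega'=\omega+dd^c\psi\geq0$ and $\widetilde\omega=\widehat\omega+\omega'$. Integration by parts gives
\[
 \int|d\psi|_{\widetilde\omega}^2\,\widetilde\omega^n\leq C\int|\psi|\,(\omega+\omega')\wedge\widetilde\omega^{n-1}\leq C\kappa\Vol(M).
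\]
Write $(\omega')^{n-1}-\omega^{n-1}=dd^c\psi\wedge\Theta$, where $\Theta$ is closed and bounded with respect to $\widetilde\omega$. By Stokes' theorem and the Cauchy--Schwarz inequality,
\[
 \Bigl|\int g\zeta\,dv\wedge dv'\wedge\bigl((\omega')^{n-1}-\omega^{n-1}\bigr)\Bigr|
 \leq C\int|d\psi|_{\widetilde\omega}\,\widetilde\omega^n\leq C\sqrt\kappa\,\Vol(M).
\]
The constant is independent of $\kappa$ and $N$. The form $\{v,v'\}\omega^n$ is a fixed multiple of $dv\wedge dv'\wedge\omega^{n-1}$. By \eqref{eq:crofton}, the integral in \eqref{eq:weak} is therefore at most $C\sqrt\kappa+C_N\eps$ in modulus. Let $j\to\infty$ and then $\kappa\to0$.

\smallskip
\noindent\emph{Step 3: passage to the limit.} By \eqref{eq:truncation},
\[
 \int\zeta\,|\{\xi,\xi'\}|\,d\mu_j\leq C\delta,
\]
with $C$ independent of $\tau$, $\delta$ and $R$. The same bound holds on $Z$ by Fatou's lemma. Each term of $\zeta(\{v,v'\}-\{\xi,\xi'\})$ contains the bounded gradient of $P_\tau v$ or $P_\tau v'$. This difference is thus bounded in $L^2$, and its integrals against $g$ converge.

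Hence \eqref{eq:weak} gives $|\int_Zg\zeta\{v,v'\}\,d\mu|\leq C\delta\sup|g|$. We may take for $g$ any finite sum of eigenfunctions, and these are uniformly dense in $C(Z)$. It follows that $\int_Z\zeta|\{v,v'\}|\,d\mu\leq C\delta$. As $\tau\to0$ and $R\to\infty$, the function $\zeta$ tends to one in measure. So $\int_Z|\{v,v'\}|\,d\mu\leq C\delta$ for every $\delta>0$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:poissonintro}]
By Lemma~\ref{lem:generate} and Corollary~\ref{cor:approx}, the forms $df$ and $df'$ are limits in measure of multiples of the forms $dv$ in Proposition~\ref{prop:bracket}. The limiting bracket is bilinear and is bounded by the product of the norms of the differentials. Hence $\{f,f'\}=0$ on $Z$. The functions $\{f_j,f_j'\}$ are uniformly bounded, so their $L^1$ norms tend to zero along the ultrafilter. Since the ultrafilter is arbitrary, they tend to zero.
\end{proof}

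\section{Sharp examples and spectral consequences}\label{sec:examples}

\subsection{Examples in every admissible dimension}
By \cite[Proposition~6.1]{Wang}, there are K\"ahler metrics $\omega_\beta$ on $\CP^1$ with $\Ric(\omega_\beta)\geq\omega_\beta$ and area $4\pi\beta$. As $\beta\to0$, they converge to an interval $I$, and $\lambda_1(\omega_\beta)\to1$. Let $\omega_{\CP^k}$ be the Fubini--Study metric with Einstein constant one. For $0\leq\nu\leq n$ and $0\leq a\leq n-\nu$, consider
\begin{equation}\label{eq:example}
 (\CP^\nu,\omega_{\CP^\nu})\times(\CP^1,\omega_\beta)^a\times(\CP^{n-\nu-a},\beta\omega_{\CP^{n-\nu-a}}).
\end{equation}
These products satisfy $\Ric(\omega)\geq\omega$. Their limiting class has numerical dimension $\nu$, and they converge to $\CP^\nu\times I^a$. This realizes every pair in Theorem~\ref{thm:fano}. When $\nu=0$, the K\"ahler class is $2\pi\beta c_1(M)$, so every value of $r$ in Theorem~\ref{thm:polarized} occurs as well.

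The degree bound in Theorem~\ref{thm:polarized} cannot be omitted when $n\geq2$. The flat tori
\[
 \bigl(\C/(\Z+i\Z)\bigr)^{n-1}\times\C/(\Z+ij^{-1}\Z)
\]
are polarized with degree $n!\,j^{n-1}$, and their limit has dimension $2n-1$.

Nor does the theorem extend to pointed limits of unbounded diameter. Take the product of a fixed hyperbolic curve with a degenerating one of fixed genus, and place the base point on the shrinking geodesic. These surfaces are canonically polarized with fixed degree, and their pointed limit has dimension three.

\subsection{The spectral thresholds}
We use two results of \cite{Wang} on limits of metrics with $\Ric(\omega_j)\geq\omega_j$.
\begin{enumerate}[label=(\alph*),leftmargin=2.5em]
\item The limits of eigenfunctions whose eigenvalues tend to one form a Lie algebra under the limiting Poisson bracket, and each abelian subalgebra has dimension at most $n$ \cite[Proposition~2.5 and Theorem~3.2]{Wang}.
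\item If $\lambda_{n^2}\to1$ and $\Vol(M_j)\to0$, then $r=2n-1$ \cite[Corollary~3.5]{Wang}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
If (i) failed, there would be a convergent sequence with $[\omega_j]$ proportional to $c_1(M_j)$, $\lambda_{n+1}\to1$ and $\Vol(M_j)\to0$. The degrees $(-K_{M_j})^n$ are bounded \cite{KMM}, so Theorem~\ref{thm:polarized} applies with $L_j=-K_{M_j}$. By \eqref{eq:poissonintro}, the Lie algebra in (a) is abelian. Its dimension is at least $n+1$, which contradicts (a). The products \eqref{eq:example} with $\nu=0$ and $a=n$ collapse and have $\lambda_n\to1$, so the index is optimal.

If (ii) failed, there would be a convergent sequence with $\lambda_{n^2}\to1$ and $\Vol(M_j)\to0$ in which no $M_j$ has the stated morphism. By (b) and Theorem~\ref{thm:fano},
\[
 2\nu\leq2n-1\leq n+\nu,
\]
and hence $\nu=n-1$. For large $j$, the manifold $M_j$ therefore maps with connected fibers onto a variety of dimension $n-1$. By adjunction, the general fiber is a smooth curve with ample anticanonical bundle, and so it is $\CP^1$. This is a contradiction.
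\end{proof}

\end{document}
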